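\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\renewcommand{\d}{\mathrm d}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\smallskip\noindent\underline{\sc Step #1.}}

\begin{document}

\title[Uniqueness by additive noise for supercritical equations]
{Uniqueness by additive noise for supercritical equations of Navier--Stokes type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an additive noise can restore uniqueness when the obstruction to well-posedness is a supercritical, energy-conserving quadratic term. On the three-dimensional torus we construct a bilinear operator with the cancellation property and the Sobolev estimates of the Euler nonlinearity. With the ordinary Laplacian and no noise, an open set of smooth data leads to blow-up and to non-unique Leray--Hopf solutions. With an arbitrarily small additive noise, every datum of positive Sobolev regularity has a pathwise unique global solution, which almost surely does not blow up. The same mechanism applies to the three-dimensional Navier--Stokes equations coupled to an auxiliary field. Without noise this field exerts only a spatially smooth force. With a small smooth noise the system is globally well posed.
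\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns uniqueness by noise for equations of the form
\begin{equation}\label{SDE}
\d X+AX\,\d t=\big(B(X,X)+f\big)\,\d t+G\,\d W,\qquad X(0)=x,
\end{equation}
on a Hilbert space $H$. Here $A$ is positive and self-adjoint, $W$ is a cylindrical Wiener process, $G$ is a bounded operator, $f$ is a deterministic force, and $B$ is bilinear with
\begin{equation}\label{cancel}
\scal{B(u,v)}{v}=0 .
\end{equation}
The model case is the Navier--Stokes system. The strength of $B$ is measured by the Sobolev estimates
\begin{equation}\label{tri}
|\scal{B(u,v)}{w}|\le C\|u\|_{s_1}\|v\|_{s_2}\|w\|_{s_3}.
\end{equation}
In two dimensions \eqref{tri} holds with the indices $(\frac12,1,\frac12)$, of total order $2$, and uniqueness follows from the energy inequality, with or without noise. In three dimensions the total order must be at least $\frac52$, and the energy is supercritical.

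The hope that an additive noise restores uniqueness in this situation is a main motivation for the theory of regularisation by noise \cite{Fla}. To our knowledge, however, there has been no supercritical equation \eqref{SDE} for which it is known to do so. We provide such equations.

\subsection{Recent literature}
The abstract theory deals with drifts that fail to be Lipschitz continuous. Pathwise uniqueness was proved in \cite{DF} for a class of H\"older drifts, and in \cite{DFPR} for bounded measurable drifts and almost every datum. The structural condition of \cite{DF} was removed in \cite{ABGS} and in \cite{ABOS}. The latter paper, which is our starting point, allows drifts in differential form and treats H\"older perturbations of the three-dimensional Navier--Stokes equations with dissipation $(-\Delta)^\gamma$, $\gamma>\frac32$. In that range the convective term is subcritical, so the noise is needed only for the H\"older perturbation.

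For the Navier--Stokes equations with additive noise one has martingale solutions \cite{FG} and strong Feller Markov selections \cite{DD,FR}. Uniqueness in law fails for analytically weak solutions \cite{HZZ}, and joint uniqueness in law fails for Leray solutions with a suitable random force \cite{BJLZ}. For the viscous dyadic model, Romito \cite{Rom} proved pathwise uniqueness for intensities of the nonlinearity at which no deterministic counterexample from smooth data is known. He also proved that, at the intensities where deterministic solutions blow up, blow-up persists under the noise.

The available positive results use multiplicative noise. They include uniqueness in law for an inviscid dyadic model \cite{BFM}, and absence of blow-up with high probability under a suitably chosen transport noise \cite{FL,Agr}; see \cite{Lan} for an averaged equation. Other state-dependent noises are considered in \cite{BK,Chen}.

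On the deterministic side, Tao \cite{Tao} proved blow-up for an averaged Navier--Stokes equation. Palasek obtained non-uniqueness from critical data \cite{Pal1} and forced blow-up \cite{Pal2} in shell models; see also \cite{CDP}. For the Navier--Stokes equations themselves, non-uniqueness is known for finite-energy weak solutions \cite{BV} and for forced Leray solutions \cite{ABC}. The unforced case is treated in \cite{HWY}, and blow-up with a smooth force has been announced in \cite{OAI}. Non-uniqueness after blow-up is studied for the complex Ginzburg--Landau equation in \cite{DS}. None of the results in this paragraph is used in our proofs.

\subsection{Discussion of the main results}
Theorem~\ref{th:1} is an abstract well-posedness result. It starts from a nonlinearity satisfying \eqref{cancel}, with no restriction to subcritical strength, and couples each mode to two rapidly damped modes through a quadratic, energy-conserving term. We call the added modes the \emph{reservoir}. If the noise acts on the reservoir, however weakly, then the equation has a global strong solution, which is pathwise unique among all finite-energy solutions.

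Theorem~\ref{th:2} gives an operator $B$ on $\T^3$ that satisfies \eqref{cancel}, and satisfies \eqref{tri} whenever $s_1+s_2+s_3>2$. For $A=-\Delta$ and $G=0$, an open set of smooth data leads to blow-up and to non-unique Leray--Hopf solutions. For $G=\varepsilon A^{-\delta}$, with any $\varepsilon>0$ and any $\delta>\frac14$, both phenomena disappear almost surely. The condition $\delta>\frac14$ is the one under which the linear equation has finite energy.

Theorem~\ref{th:3} treats the Navier--Stokes equations with a reservoir. Without noise, this system contains the Navier--Stokes equations as an invariant subsystem, and for all smooth data the reservoir exerts only a spatially smooth force. With a small smooth noise, which need not act on the velocity at all, the system is globally well posed.

\subsection{Main novelties}
The noise is additive and arbitrarily small. The conclusion holds with probability one, for all times and for data of any size. The nonlinearity is smooth and the dissipation is below the range covered by energy methods, so the failure of uniqueness that the noise removes is caused by supercriticality alone.

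Moreover, the noise does not merely avoid an exceptional set of data. The blow-up in Theorem~\ref{th:2} is stable under perturbations of the datum in every Sobolev space of positive order. Consequently, even a stable deterministic blow-up does not imply blow-up with positive probability under a non-degenerate additive noise.

We do not settle the problem for the unmodified Navier--Stokes equations. Our operators are designed for the purpose, in the spirit of \cite{Tao}. The operator of Theorem~\ref{th:2} obeys the $L^2$-based estimates \eqref{tri}, and we do not claim that it is an averaged Euler operator in the sense of \cite{Tao}. Data that are merely square integrable are not covered by our uniqueness results.

\subsection{Technical strategy}
No Kolmogorov equation is used. When a mode exceeds a threshold of critical or subcritical size, one of its two reservoir modes becomes linearly unstable and, once excited, drains it. The question is how far the instability has to amplify. Without noise, a reservoir mode with damping rate $\Lambda$ has size $e^{-\Lambda t/2}$ or less when a singularity reaches it, and there is no time to amplify it. With noise, it is seeded afresh at every moment, at a size such as a negative power of $\Lambda$. We show by a supermartingale argument that no adapted feedback can then hold it back. This yields an a priori bound at the critical level, for every solution.

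The deterministic part of Theorem~\ref{th:2} uses the amplifier and pump gates of \cite{Tao}, and his idea of a delayed but abrupt transfer of energy. We arrange the amplifiers as in the Toda lattice, whose sorting property \cite{Mos} produces the transfer. The cascade leaves a fixed fraction of the energy at each level. This remainder powers a linear amplifier, which carries a signal from infinite frequency down to a fixed one. Non-uniqueness through an inverse cascade appears, with other mechanisms, in \cite{Pal1,CDP}. In finite dimensions, related effects of noise on invariant sets and on explosion are studied in \cite{CH,HM}.

\subsection{Structure of the paper}
Section~\ref{sec:main} contains the assumptions and the statements. Section~\ref{sec:res} proves the a priori bound, and Section~\ref{sec:proof} deduces Theorem~\ref{th:1}. Theorems~\ref{th:2} and \ref{th:3} are proved in Section~\ref{sec:ex}. Appendix~\ref{sec:app} analyses the deterministic cascade.

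\section{Assumptions and main results}\label{sec:main}

\subsection{Notation}
The norm and the scalar product of $H$ are $\|\cdot\|$ and $\scal\cdot\cdot$. When a time horizon $T$ is fixed, we write $h^*:=\sup_{[0,T]}|h|$. For unit vectors $\phi_1,\phi_2,\phi_3$ we put
\[
R[\phi_1;\phi_2,\phi_3](u,v):=\scal u{\phi_1}\big(\scal v{\phi_2}\phi_3-\scal v{\phi_3}\phi_2\big).
\]
Each such operator satisfies \eqref{cancel}.

On $\T^3=(\R/2\pi\mathbb Z)^3$, we denote by $\HH$ the space of square integrable, divergence-free fields with zero mean, and by $\Pi$ the projection onto $\HH$. The space $\HH^s:=D((-\Delta)^{s/2})$ has norm $\|\cdot\|_s$.

In all our equations $H$ has an orthonormal basis that diagonalises $A$ and $G$, and each coordinate of $B$ in this basis is a bounded bilinear form on $H$.

\begin{defn}
A \emph{finite-energy solution} to \eqref{SDE} is an adapted process $X$, on a filtered probability space carrying the Wiener process $W$, such that almost surely $X$ is bounded in $H$ on bounded time intervals and each coordinate of \eqref{SDE} holds in integrated form. It is \emph{strong} if it is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} means that two finite-energy solutions with the same datum, filtration and Wiener process are indistinguishable.

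If $G=0$, a \emph{Leray--Hopf solution} is a finite-energy solution in $L^2_{\rm loc}(\R_+;D(A^{1/2}))$ such that
\[
\|X(t)\|^2+2\int_r^t\|A^{1/2}X\|^2\le\|X(r)\|^2+2\int_r^t\scal fX
\]
for $r=0$ and for almost every $r>0$, and for all $t\ge r$.
\end{defn}

\subsection{Assumptions}
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $H=H_0\oplus H_1$, with orthonormal bases $(e_k)_{k\ge1}$ of $H_0$ and $(g_k^+,g_k^-)_{k\ge1}$ of $H_1$. Moreover $Ae_k=\lambda_ke_k$ and $Ag_k^\pm=\Lambda_kg_k^\p m$, where $1\le\lambda_k\le\Lambda_k$ and $\lambda_k\to\infty$.
\item\label{H2} $B_0$ is a bilinear operator on $H_0$ that satisfies \eqref{cancel} on finite combinations of the $e_k$. Its coordinates $B_k:=\scal{B_0(\cdot,\cdot)}{e_k}$ satisfy $|B_k(u,v)|\le\Phi_k\|u\|\|v\|$.
\item\label{H3} There are $\theta_k\in(0,1]$ with $\sum_k\theta_k^2<\infty$ such that, with $\|u\|_\theta:=\sup_k|\scal u{e_k}|/\theta_k$,
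\[
|B_k(u,v)|\le\tfrac1{100}\lambda_k\theta_k\|u\|_\theta\|v\|_\theta ,
\]
and, for each fixed $j$,
\[
\sup_{\|v\|_\theta\le1}\big(|B_k(e_j,v)|+|B_k(v,e_j)|\big)=o(\lambda_k\theta_k)\quad\text{as }k\to\infty.
\]
\item\label{H4} $Ge_k=\sigma_ke_k$ and $Gg_k^\pm=\sigma_k^\pm g_k^\pm$, with $\sigma_k\ge0$ and $\sigma_k^\pm>0$. There are $L_k\ge1$ such that
\[
L_k(\Phi_k+\lambda_k\theta_k)=o(\Lambda_k\theta_k),\qquad
\sum_{k,\pm}\Lambda_k\Big(1+\frac{\Lambda_k^{1/2}}{\sigma_k^\pm}\Big)e^{-L_k/4}<\infty .
\]
\item\label{H5} With $\bar\sigma_k:=\max\{\sigma_k,\sigma_k^+,\sigma_k^-\}$,
\[
\sum_k\bar\sigma_k^2\big(1+\Lambda_k^2\theta_k^{-2}\lambda_k^{-5/2}\big)<\infty .
\]
The force $f=\sum_kf_ke_k$ is measurable and locally bounded in $H_0$, and $f_k^*=o(\lambda_k\theta_k)$ for every $T$.
\end{enumerate}
Assumption \ref{H3} says that the thresholds $\theta_k$ are of critical or subcritical size for $B_0$. It does not say that the energy controls $\|\cdot\|_\theta$. Assumption \ref{H4} says that the reservoir is faster than $B_0$ and that the noise is not too small on it. Note that \ref{H4} and \ref{H5} are unchanged if $G$ is multiplied by any $\varepsilon>0$.

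We put $K_k:=\Lambda_k/\theta_k$ and
\begin{equation}\label{B}
B:=B_0+\sum_kK_k\big(R[g_k^+;e_k,g_k^+]-R[g_k^-;e_k,g_k^-]\big).
\end{equation}
Let $u=\sum_ku_ke_k$ be the component of $X$ in $H_0$, and let $z_k^\pm:=\scal X{g_k^\pm}$. Then \eqref{SDE} reads
\begin{equation}\label{cell}
\begin{aligned}
\d u_k&=\big(-\lambda_ku_k+B_k(u,u)+f_k-K_k(z_k^+)^2+K_k(z_k^-)^2\big)\,\d t+\d w_k,\\
\d z_k^\pm&=(-\Lambda_k\pm K_ku_k)\,z_k^\pm\,\d t+\d w_k^\pm ,
\end{aligned}
\end{equation}
where $w_k$ and $w_k^\pm$ are Brownian motions with variances $\sigma_k^2t$ and $(\sigma_k^\pm)^2t$.

Finally, let $\theta_k':=\theta_k(\lambda_k/\Lambda_k)^{1/2}$. We denote by $\X\subset H$ the Banach space of vectors with $u_k=o(\theta_k)$ and $z_k^\pm=o(\theta_k')$, with the norm $\sup_{k,\pm}\max\{|u_k|/\theta_k,|z_k^\pm|/\theta_k'\}$.

\subsection{Main results}

\begin{theorem}[Well-posedness by noise]\label{th:1}
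Assume \ref{H1}--\ref{H5}, and let $B$ be given by \eqref{B}. For every $x\in\X$, equation \eqref{SDE} has a global strong solution, and pathwise uniqueness holds among finite-energy solutions. The paths of the solution belong to $C(\R_+;\X)$ almost surely.
\end{theorem}

\begin{theorem}[An equation of Navier--Stokes type]\label{th:2}
Let $H=\HH$, $A=-\Delta$ and $f=0$. There is a bilinear operator $B$ that satisfies \eqref{cancel}, satisfies \eqref{tri} for all real $s_1,s_2,s_3$ with $s_1+s_2+s_3>2$, and has the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $G=0$. There are a smooth field $x_*$, a time $T_*>0$, and a set $\mathcal U\subset\HH$ that contains a ball around $x_*$ in every $\HH^s$, $s>0$, such that the following holds for every $x\in\mathcal U$. Equation \eqref{SDE} has two global Leray--Hopf solutions that belong to $C([0,T_*];\HH)$ and are different on $[0,T_*]$. No Leray--Hopf solution is bounded on $[0,T_*]$ in any $\HH^s$ with $s>0$.
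\item Let $G=\sigma(A)$, where, for some $\varepsilon,C,p>0$ and $\delta>\frac14$,
\[
\varepsilon\exp\big(-\log^p(2+\lambda)\big)\le\sigma(\lambda)\le C\lambda^{-\delta}\qquad(\lambda\ge1).
\]
Let $0<s<2\delta-\frac12$ and $x\in\HH^s$. Then \eqref{SDE} has a global strong solution, with paths in $C(\R_+;\HH^s)$, and pathwise uniqueness holds among finite-energy solutions.
\end{enumerate}
\end{theorem}

Part (ii) covers $G=\varepsilon A^{-\delta}$. It also covers spatially smooth noises, and for these smooth data give smooth solutions.

For the last result, let $(e_k)$ be the real Fourier basis of $\HH$. Write $A_0=-\Delta$, $A_0e_k=\lambda_ke_k$ and $u\star v:=\sum_ku_kv_ke_k$. For a constant $\kappa>0$, consider on $\HH\times\HH\times\HH$ the system
\begin{equation}\label{NS}
\begin{aligned}
\d u+\big(A_0u+\Pi(u\cdot\nabla)u\big)\d t&=\big(f-\kappa A_0^3(z^+\star z^+-z^-\star z^-)\big)\d t+\textstyle\sum_ke_k\,\d w_k,\\
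\d z^\pm+A_0^2z^\pm\,\d t&=\pm\kappa A_0^3(u\star z^\pm)\,\d t+\textstyle\sum_ke_k\,\d w_k^\pm .
\end{aligned}
\end{equation}
Its nonlinear terms conserve $\|u\|^2+\|z^+\|^2+\|z^-\|^2$.

\begin{theorem}[Navier--Stokes equations with a reservoir]\label{th:3}
There is $\kappa_0$ such that the following holds for $\kappa\ge\kappa_0$. Let the initial datum be smooth, and let $f$ be measurable and locally bounded in time with values in every $\HH^s$.
\begin{enumerate}[label=\rm(\roman*)]
\item Without noise, for every Leray--Hopf solution to \eqref{NS}, the fields $z^\pm$ and the force $A_0^3(z^+\star z^+-z^-\star z^-)$ are locally bounded in time in every $\HH^s$.
\item Suppose that $\bar\sigma_k$ decays faster than any power of $\lambda_k$, and that $\sigma_k^\pm\ge\varepsilon\exp(-\lambda_k^{1/5})$ for some $\varepsilon>0$. Then \eqref{NS} has a global strong solution, continuous in time in every Sobolev space, and pathwise uniqueness holds among finite-energy solutions.
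\end{enumerate}
\end{theorem}

\begin{remark}
Without noise, $(u,0,0)$ solves \eqref{NS} whenever $u$ solves the Navier--Stokes equations. Hence every blow-up for these equations is a blow-up for \eqref{NS}. Also, by \cite{BV}, the system with $f=0$ has infinitely many finite-energy solutions starting from zero. Part (ii) restores uniqueness in this same class. For the Navier--Stokes equations alone, an additive noise does not restore uniqueness among analytically weak solutions \cite{HZZ}.
\end{remark}

\section{The reservoir}\label{sec:res}
In this section we prove that no solution can exceed the thresholds by more than a factor $4$ at high frequencies. We measure the three unknowns in \eqref{cell} in units of $\theta_k$, and time in units of $1/\Lambda_k$. The equation for $Y=(b,\zeta_+,\zeta_-):=(u_k,z_k^+,z_k^-)/\theta_k$ then takes the form
\begin{equation}\label{Y}
\d Y=\big(F(Y)+\phi\big)\,\d r+\d\hat w,\qquad
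F(Y):=\big(\zeta_-^2-\zeta_+^2,\ (b-1)\zeta_+,\ -(b+1)\zeta_-\big).
\end{equation}
Only the first component of $\phi$ is nonzero. Note that $F(Y)\cdot Y=-|\zeta|^2$, where $\zeta=(\zeta_+,\zeta_-)$.

\subsection{Two lemmas}
The first lemma is deterministic. It shows that $Y$ can become large only if an instability is present for a long time.

\begin{lemma}\label{lem:det}
There is an absolute constant $c_*>0$ with the following property. Let $L\ge1$, and let $Y$ be a continuous solution to \eqref{Y} on $[0,r_1]$ with $|Y(0)|\le1$, $|Y|\le4$ and $|Y(r_1)|=4$. Suppose that $|\phi|\le c_*/L$, and that $|\hat w(r)-\hat w(r')|\le c_*/L$ whenever $|r-r'|\le L$. Then $r_1>L$, and $|b|\ge3$ on $[r_1-L,r_1]$.
\end{lemma}

\begin{proof}
Let $r_0:=\max\{r_1-L,0\}$ and $\bar Y=(\bar b,\bar\zeta):=Y-\hat w+\hat w(r_0)$. On $[r_0,r_1]$ we have $\bar Y'=F(\bar Y)+O(c_*/L)$, since $F$ is locally Lipschitz. Therefore
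\[
|\bar Y(r_1)|^2+2\int_r^{r_1}|\bar\zeta|^2\le|\bar Y(r)|^2+Cc_*,\qquad r_0\le r\le r_1 .
\]
Since $|\bar Y(r_1)|^2\ge16-Cc_*$ and $|\bar Y(r)|^2\le16+Cc_*$, we obtain
\[
|\bar Y|^2\ge16-Cc_*\quad\text{on }[r_0,r_1],\qquad\int_{r_0}^{r_1}|\bar\zeta|^2\le Cc_* .
\]
For small $c_*$ the first inequality excludes $r_0=0$, so the interval has length $L\ge1$. The second then gives a time at which $|\bar\zeta|^2\le Cc_*$, and hence $\bar b^2\ge16-Cc_*$. Finally $|\bar b'|\le|\bar\zeta|^2+Cc_*/L$, so the oscillation of $\bar b$ on the interval is at most $Cc_*$. The claim follows for small $c_*$.
\end{proof}

The second lemma shows that an unstable mode driven by noise cannot stay small, whatever adapted rule determines its growth rate.

\begin{lemma}\label{lem:prob}
Let $\d\zeta=\rho\,\zeta\,\d r+\varsigma\,\d\mathsf B$, where $\mathsf B$ is a real Brownian motion, $\varsigma>0$, and $\rho$ is continuous and adapted. For every deterministic interval of length $L/2$, the probability that $\rho\ge2$ and $|\zeta|\le4$ throughout the interval is at most $(1+4/\varsigma)e^{-L/4}$.
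\end{lemma}

\begin{proof}
We may assume that the interval is $[0,L/2]$. Put $\varphi:=(\zeta^2+\varsigma^2)^{-1/2}$. By It\^o's formula, when $\rho\ge2$ the drift of $\varphi$, divided by $\varphi$, equals
\[
-\frac{\rho\zeta^2+\varsigma^2/2}{\zeta^2+\varsigma^2}+\frac{3\varsigma^2\zeta^2}{2(\zeta^2+\varsigma^2)^2}
\le\frac{-2\zeta^2-\varsigma^2/2+3\zeta^2/2}{\zeta^2+\varsigma^2}=-\frac12 .
\]
Thus $e^{r/2}\varphi$, stopped when $\rho$ first falls below $2$, is a nonnegative supermartingale. Its initial value is at most $1/\varsigma$. On the event in question its final value is at least $e^{L/4}/(4+\varsigma)$. Markov's inequality concludes the proof.
\end{proof}

\subsection{Uniform estimates}
Fix $T>0$. Let $\xi_k$ be the sum of the $\frac14$-H\"older seminorms of $w_k,w_k^+,w_k^-$ on $[0,T]$. Since $\E\xi_k^2\le C_T\bar\sigma_k^2$, assumption \ref{H5} gives
\begin{equation}\label{xi}
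\xi_k=o\big(\theta_k\lambda_k^{5/4}\Lambda_k^{-1}\big)\quad\text{almost surely}.
\end{equation}
Let $Z_k$ and $Z_k^\pm$ be the stochastic convolutions of $w_k$ and $w_k^\pm$, with rates $\lambda_k$ and $\Lambda_k$. Integration by parts gives
\[
\int_0^te^{-\lambda(t-r)}\,\d w(r)=e^{-\lambda t}w(t)+\lambda\int_0^te^{-\lambda(t-r)}\big(w(t)-w(r)\big)\,\d r .
\]
Hence, almost surely,
\begin{equation}\label{Z}
Z_k^*+(Z_k^\pm)^*\le C\xi_k\lambda_k^{-1/4}=o(\theta_k').
\end{equation}

\begin{proposition}\label{prop:est}
Assume \ref{H1}--\ref{H5}, and let $X$ be a finite-energy solution with datum in $\X$. Almost surely, $u_k^*\le4\theta_k$ for all sufficiently large $k$.
\end{proposition}

\begin{proof}
For each $k$ we use the rescaled equation \eqref{Y}, on the interval $[0,\Lambda_kT]$. The noises driving $\zeta_\pm$ have intensities
\[
\varsigma_\pm=\sigma_k^\pm\theta_k^{-1}\Lambda_k^{-1/2}\ge\sigma_k^\pm\Lambda_k^{-1/2}.
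\]
Let $\Omega_k$ be the event that, for one of the two signs, $\pm b\ge3$ and $|\zeta_\pm|\le4$ throughout one of the intervals $[jL_k/2,(j+1)L_k/2]$, $j\in\mathbb N$, contained in $[0,\Lambda_kT]$. There are at most $2\Lambda_kT$ such intervals. Lemma~\ref{lem:prob}, with $\rho=\pm b-1$, and \ref{H4} give $\sum_k\mathbb P(\Omega_k)<\infty$. So almost surely only finitely many $\Omega_k$ occur.

Fix an outcome for which this is true, \eqref{xi} holds, and $\mathsf R:=\sup_{[0,T]}\|X\|$ is finite. For large $k$ we have $|Y(0)|\le1$. As long as $|Y|\le4$,
\[
|\phi|\le\frac{\Phi_k\mathsf R^2+f_k^*+4\lambda_k\theta_k}{\Lambda_k\theta_k}=o(1/L_k).
\]
By \ref{H4}, $L_k\le\Lambda_k/\lambda_k$ for large $k$. The oscillation of $\hat w$ over an interval of length $L_k$ is therefore at most
\[
\frac{\xi_k}{\theta_k}\Big(\frac{L_k}{\Lambda_k}\Big)^{1/4}\le\frac1{L_k}\,\frac{\xi_k\Lambda_k}{\theta_k\lambda_k^{5/4}}=o(1/L_k).
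\]
Thus Lemma~\ref{lem:det} applies for large $k$. If $|Y|$ reached the value $4$, there would be an interval of length $L_k$ on which $|b|\ge3$ and $|Y|\le4$, and $\Omega_k$ would occur. Hence $|Y|<4$ on $[0,\Lambda_kT]$ for all large $k$.
\end{proof}

\section{Proof of the abstract result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:1}]
Steps 1 and 2 are pathwise, on a fixed interval $[0,T]$.

\step1 We show that every finite-energy solution belongs to $C([0,T];\X)$. Put $U:=\limsup_ku_k^*/\theta_k$. By Proposition~\ref{prop:est}, $U\le4$. Split $u$ into finitely many low modes and a tail whose norm $\|\cdot\|_\theta$ is at most $U+\eta$, with $\eta>0$ arbitrary. The two parts of \ref{H3} give
\begin{equation}\label{limsup}
\limsup_k\frac{B_k(u,u)^*}{\lambda_k\theta_k}\le\frac{U^2}{100}\le0.16 .
\end{equation}
Let $k$ be large, and let $[0,t_1]$ be the largest interval in $[0,T]$ on which $|u_k|\le\theta_k/2$. On this interval $v:=z_k^\pm-Z_k^\pm$ satisfies
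\[
|v|'\le-\tfrac12\Lambda_k|v|+\tfrac12\Lambda_k(Z_k^\pm)^* .
\]
Together with Duhamel's formula for $u_k$, this gives on $[0,t_1]$
\begin{align}
|z_k^\pm|&\le|z_k^\pm(0)|+2(Z_k^\pm)^*,\label{zbound}\\
|u_k|&\le|u_k(0)|+Z_k^*+\lambda_k^{-1}\Big(f_k^*+K_k\max_\pm\sup_{[0,t_1]}|z_k^\pm|^2+B_k(u,u)^*\Big).\label{ubound}
\end{align}
By \eqref{Z}, the right-hand side of \eqref{zbound} is $o(\theta_k')$. Since $K_k(\theta_k')^2=\lambda_k\theta_k$, the right-hand side of \eqref{ubound} is at most $(U^2/100+o(1))\theta_k$, which is less than $\theta_k/2$.

Hence $t_1=T$ for large $k$, and \eqref{zbound}--\eqref{ubound} hold on $[0,T]$. It follows that $U\le U^2/100$, so $U=0$. Thus $u_k^*=o(\theta_k)$ and $(z_k^\pm)^*=o(\theta_k')$. As all coordinates are continuous, $X\in C([0,T];\X)$.

\step2 We prove pathwise uniqueness. Let $X$ and $\tilde X$ be two solutions with the same datum and noise, and put $D(t):=\sup_{r\le t}\|X(r)-\tilde X(r)\|_\X$. This is finite by Step 1. The splitting used for \eqref{limsup}, now with $U=0$, gives for $r\le t$
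\[
|B_k(u,u)-B_k(\tilde u,\tilde u)|(r)\le|B_k(u-\tilde u,u)|(r)+|B_k(\tilde u,u-\tilde u)|(r)\le o(1)\,\lambda_k\theta_kD(t).
\]
Here and in the next display $o(1)\to0$ as $k\to\infty$, uniformly in $r$ and $t$. By Step 1 we also have, on $[0,t]$,
\[
K_k\big|(z_k^\pm)^2-(\tilde z_k^\pm)^2\big|\le o(1)\,\lambda_k\theta_kD(t),\qquad
K_k\big|u_kz_k^\pm-\tilde u_k\tilde z_k^\pm\big|\le o(1)\,\Lambda_k\theta_k'D(t).
\]
By Duhamel's formula, there is $k_0$ such that the coordinates of $X-\tilde X$ with $k\ge k_0$, divided by their weights, are at most $D(t)/2$ on $[0,t]$. The finitely many others are at most $C\int_0^tD$, by \ref{H3}. Hence $D(t)\le C\int_0^tD$, and $D=0$.

\step3 We prove existence. Project \eqref{SDE} onto the span of $e_k,g_k^\pm$, $k\le N$. The projected nonlinearity satisfies \eqref{cancel}, and $G$ is Hilbert--Schmidt. So the Galerkin solutions are global, and they satisfy
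\[
\E\sup_{[0,T]}\|X^N\|^2+\E\int_0^T\|A^{1/2}X^N\|^2\le C_T .
\]
Each coordinate of the nonlinearity is a bounded quadratic form on $H$, and $A$ has compact resolvent. As in \cite{FG}, the laws are therefore tight in $L^2(0,T;H)$, each coordinate is tight in $C([0,T])$, and every limit point is a finite-energy solution. By Step 2 and the Yamada--Watanabe theorem \cite{Kur}, weak existence and pathwise uniqueness give a strong solution on any stochastic basis.
\end{proof}

\section{Examples}\label{sec:ex}
We will use twice the classical weak--strong inequality. Let $G=0$, let $X$ be a Leray--Hopf solution, and let $\tilde X$ be a solution with the same datum that is regular enough to serve as a test function. Combining the energy inequality for $X$, the energy identity for $\tilde X$, and \eqref{cancel}, one finds for $D=X-\tilde X$
\begin{equation}\label{WS}
\tfrac12\|D(t)\|^2+\int_0^t\|A^{1/2}D\|^2\le\int_0^t|\scal{B(D,\tilde X)}{D}| .
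\end{equation}

\subsection{An equation of Navier--Stokes type}
We first construct the operator of Theorem~\ref{th:2}. Fix a large integer $m$. All requirements on $m$ below are absolute. For $n\ge m$ put
\begin{equation}\label{par}
\begin{gathered}
\ell_n:=\lceil(n!)^{1/4}\rceil^2,\qquad\nu_n:=\ell_{n+3},\qquad\omega_n:=e^n\ell_n,\qquad E_n:=(4/5)^n,\\
c_n:=\omega_n/E_n,\qquad\kappa_n:=15\,\nu_{n+1}/E_n,\qquad\theta_n:=e^{-3n/2},\qquad\Lambda_n:=\lceil e^{2n}\rceil^2\ell_n .
\end{gathered}
\end{equation}
Then $\ell_{n+1}/\ell_n\sim\sqrt n$, so $\ell_n$ grows faster than any exponential. Moreover $\kappa_n\le c_n\le e^{1.23n}\ell_n$.

Choose orthonormal real Fourier modes $\psi_n^a,\psi_n^b,\psi_n^y\in\HH$, with wave vectors along the first axis and eigenvalues $\ell_n,\ell_n,\nu_n$. Let $H_0$ be their closed span, and define
\begin{align*}
B_0:=\sum_{n\ge m}\Big(&c_nR[\psi_n^a;\psi_n^a,\psi_{n+1}^b]+2c_nR[\psi_n^a;\psi_n^b,\psi_n^a]\\
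&+e^{-4n}c_nR[\psi_n^b;\psi_n^b,\psi_n^a]+\kappa_nR[\psi_{n+1}^y;\psi_n^y,\psi_n^b]\Big).
\end{align*}
If $a_n,b_n,y_n$ are the coordinates of $u$, and $a_{m-1}:=0$, then the coordinates of $B_0(u,u)$ are
\begin{equation}\label{chain}
\begin{aligned}
\psi_n^a&:\quad c_na_n(2b_n-b_{n+1})+e^{-4n}c_nb_n^2,\\
\psi_n^b&:\quad c_{n-1}a_{n-1}^2-2c_na_n^2-e^{-4n}c_na_nb_n+\kappa_ny_ny_{n+1},\\
\psi_n^y&:\quad-\kappa_nb_ny_{n+1}.
\end{aligned}
\end{equation}

To each of $\psi_n^a,\psi_n^b,\psi_n^y$ we assign the threshold $\theta_n$ and two reservoir modes with eigenvalue $\Lambda_n$. These six modes are chosen among the eight real Fourier modes with that eigenvalue whose wave vectors lie along the second or third axis. We say that all nine modes have \emph{index} $n$. Let $H_1$ be the closed span of the reservoir modes, and define $B$ by \eqref{B}, with $K_n=\Lambda_n/\theta_n$. The operator $B$ depends only on the components of its arguments in $H_0\oplus H_1$, and takes values in the span of these modes. On the orthogonal complement $H_2$ the equation is linear.

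The cancellation \eqref{cancel} holds term by term. For each $n$, the operator $B$ has ten terms. Their coefficients are at most $e^{Cn}\ell_n$, and the eigenvalues of their modes lie in $[\ell_n,e^{Cn}\ell_n]$. Hence \eqref{tri} holds with a constant bounded by
\[
\sum_ne^{C'n}\ell_n^{\,1-(s_1+s_2+s_3)/2},\qquad C'=C'(s_1,s_2,s_3).
\]
This is finite when $s_1+s_2+s_3>2$.

\begin{proof}[Proof of Theorem~\ref{th:2}\,{\rm(ii)}]
For a mode of $H_0$ with index $n$, \ref{H2} holds with $\Phi=Cc_n$. Such a mode interacts in $B_0$ only with modes of index $n-1$, $n$ or $n+1$, and
\[
Cc_n\theta_{n-1}^2\le Ce^{-n/4}\ell_n\theta_n .
\]
This gives \ref{H3} for large $m$. Take $L=e^n$. Then $L(\Phi+\nu_n\theta_n)/(\Lambda_n\theta_n)\le Ce^{-n/4}$. Since $\log\Lambda_n\le n^2$, the series in \ref{H4} converges. Assumption \ref{H5} holds because $\ell_n$ grows faster than any exponential. For the same reason, the projection of $x\in\HH^s$ onto $H_0\oplus H_1$ belongs to $\X$.

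Theorem~\ref{th:1} now gives strong existence and pathwise uniqueness on $H_0\oplus H_1$. The stochastic convolution $W_A$ has paths in $C(\R_+;\HH^s)$, because $s<2\delta-\frac12$; see \cite[Chapter 5]{DZ}. The component of $X$ in $H_2$ is that of $e^{-tA}x+W_A(t)$.

It remains to prove regularity. On $[0,T]$, the coordinates of index $n$ of $x$ and of $W_A$ are $O(\ell_n^{-s/2})$. By \eqref{zbound}, the same is true of the reservoir coordinates of $X$. Put $U_n:=\max\{a_n^*,b_n^*,y_n^*\}$, and recall that $U_n=o(\theta_n)$. For large $n$, \eqref{ubound} gives
\[
U_n\le C\ell_n^{-s/2}+Ce^{-n/4}\max_{|j-n|\le1}U_j .
\]
Multiply by $\rho_n:=\min\{\ell_n^{s/2},N\}$, and note that $\rho_n\le Cn^{s/4}\rho_{n-1}$. We obtain $\sup_n\rho_nU_n\le C+\frac12\sup_n\rho_nU_n$, with $C$ independent of $N$. Letting $N\to\infty$ gives $U_n=O(\ell_n^{-s/2})$.

Hence the coordinates of index $n$ of $\int_0^te^{-(t-r)A}B(X,X)\,\d r$ are at most $Ce^{Cn}\ell_n^{-s}$. The corresponding series converges in $\HH^s$, uniformly on $[0,T]$.
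\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}\,{\rm(i)}]
Put $x_*:=E_m\psi_m^b$ and $T_*:=1/\ell_m$. Choose $m'\ge m+2$ such that $\ell_n\theta_n^2\ge4\omega_m$ for all $n\ge m'$. Let $\mathcal U$ be the set of $x\in\HH$ such that each coordinate of index $n$ of $x-x_*$ has modulus at most
\[
e^{-20n}\quad\text{if }n\ge m',\qquad e^{-20n-K_nT_*}\quad\text{if }m\le n<m' .
\]
This set contains a ball around $x_*$ in each $\HH^s$, $s>0$. Fix $x\in\mathcal U$. The component of the solution in $H_2$ is the heat flow, and we disregard it.

\step1 We define the approximations. For $M>m$, project the equation onto the modes $\psi_n^a,\psi_n^y$ with $n\le M$, the modes $\psi_n^b$ with $n\le M+1$, and their reservoir modes. Let $X^{M,0}$ be the solution of this Galerkin system. For $c=\pm1$, let $X^{M,c}$ be the solution of the same system, except that $y_M$ jumps by $c\pi_M$ at a time $\tau<T_*$. The time $\tau$ and the number $\pi_M\in(0,e^{-2M}]$ will be read off from $X^{M,0}$ in Step 3, after the case $c=0$ has been dealt with. In all three cases the energy identity gives
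\begin{equation}\label{energy}
\|X^{M,c}\|\le1,\qquad\int_0^\infty\|A^{1/2}X^{M,c}\|^2\le1 .
\end{equation}

Let $[0,T')$ be the largest interval in $[0,T_*)$ on which
\begin{equation}\label{outer}
|y_n(t)|\le ne^{-2n},\qquad|z(t)|\le2e^{-20n}e^{-\Lambda_nt/2}
\end{equation}
for all $n$ and for every reservoir coordinate $z$ of index $n$. We will improve both bounds, which proves that $T'=T_*$. By \eqref{outer}, the force exerted by the reservoir on a mode of index $n$ is at most $\ell_ne^{-30n}$, and its $L^1(0,T')$ norm is at most $4e^{-38n}$. Also
\[
\kappa_n|y_ny_{n+1}|/E_n\le Cn^4(25/16)^ne^{-4n}\ell_n\le\tfrac12\ell_ne^{-3n}.
\]
So by \eqref{chain}, the functions $\alpha_n:=a_n/E_n$ and $\beta_n:=b_n/E_n$ satisfy on $[0,T')$ the system \eqref{ab} of Lemma~\ref{lem:cascade}, with admissible errors and data. We set the errors equal to zero after $T'$ and continue the solution of \eqref{ab}. It is global, because the nonlinear terms conserve $\sum_nE_n^2(\alpha_n^2+\beta_n^2)$. The conclusions of the lemma, and its times $s_n$, are now available.

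\step2 We show that the reservoir stays at rest. Let $z$ be a reservoir coordinate of index $n$, attached to the coordinate $u$. Then
\[
z(t)=z(0)\exp\Big(-\Lambda_nt\pm K_n\int_0^tu\Big).
\]
If $n<m'$, then $|u|\le1$ and the definition of $\mathcal U$ give $|z(t)|\le e^{-20n}e^{-\Lambda_nt}$.

If $n\ge m'$, we claim that $\int_0^t|u|\le\theta_nt/2$ for $t\le T'$. For $t\le1/\omega_m\le s_m$, this follows from Lemma~\ref{lem:cascade}(b) and \eqref{outer}, which give $|u|\le\theta_n/2$. For $t\ge1/\omega_m$, \eqref{energy} gives
\[
\int_0^t|u|\le(t/\ell_n)^{1/2}\le t(\omega_m/\ell_n)^{1/2}\le\theta_nt/2 .
\]
Hence $|z(t)|\le e^{-20n}e^{-\Lambda_nt/2}$ in all cases. This improves the second bound in \eqref{outer}.

\step3 We follow the signal. On $[0,T')$, apart from the jump,
\[
\dot y_n=-\nu_ny_n-15\,\nu_{n+1}\beta_ny_{n+1}+r_n,\qquad y_{M+1}:=0,
\]
where $r_n$ is the force of the reservoir and $|y_n(0)|+\|r_n\|_{L^1}\le e^{-19n}$. We regard $\beta_n$ and $r_n$ as given. Let $v_n$ solve this linear system, with the same data and without the jump, and put
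\[
I_n:=\max\big\{\|v_n\|_{L^\infty(0,T')},\ \nu_n\|v_n\|_{L^1(0,T')}\big\}.
\]
Since $|\beta_n|\le2$, Duhamel's formula gives $I_n\le e^{-19n}+30I_{n+1}$. Hence $I_n\le2e^{-19n}$. If $c=0$, then $y_n=v_n$, the first bound in \eqref{outer} is improved, and $T'=T_*$.

We now define $\tau:=s_M$, using $X^{M,0}$. By Lemma~\ref{lem:cascade}(a), we have $\tau\le T_*/2$ and $\ell_n(\tau-s_n)\le Cne^{-n}$. By part (d) of the lemma, $-\beta_n(\tau)\in[0.5,0.7]$ for $n\le M$. We define
\[
\pi_n:=e^{-2m}\prod_{j=m}^{n-1}\big(-15\,\beta_j(\tau)\big)^{-1},\qquad m\le n\le M .
\]
Since $7.5>e^2$, we have $0<\pi_n\le e^{-2n}$.

Let $c=\pm1$. The solution coincides with $X^{M,0}$ before $\tau$, so it has the same times $s_n$. The bounds \eqref{outer} remain strict just after the jump, so $T'>\tau$. By Lemma~\ref{lem:cascade}(d),
\begin{equation}\label{phi}
\phi_n(t):=\beta_n(t)/\beta_n(\tau)=e^{-\ell_n(t-\tau)}+O(n^{-4}),\qquad t\ge\tau .
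\end{equation}
By linearity, $y_n=v_n+c\,\pi_n\mu_n/\nu_n$ on $[0,T')$. Here $\mu_n=0$ before $\tau$, and for $t\ge\tau$
\[
\mu_M(t)=\nu_Me^{-\nu_M(t-\tau)},\qquad\mu_n(t)=\nu_n\int_\tau^te^{-\nu_n(t-r)}\phi_n(r)\mu_{n+1}(r)\,\d r .
\]
Integrals without limits below are taken over $[\tau,\infty)$. From \eqref{phi} we get $\int|\mu_n|\le(1+Cn^{-4})\int|\mu_{n+1}|$. Therefore $\int|\mu_n|\le\frac32$ and $|\mu_n|\le2\nu_n$. It follows that $|y_n|\le3e^{-2n}$, which improves \eqref{outer}. Thus $T'=T_*$ also for $c=\pm1$.

The moments $J_n:=\int(t-\tau)|\mu_n|\,\d t$ satisfy $J_M=1/\nu_M$ and
\[
J_n\le(1+Cn^{-4})(J_{n+1}+2/\nu_n).
\]
Hence $J_n\le C/\nu_n$. Since $\int\mu_n=\int\phi_n\mu_{n+1}$ and $\ell_n/\nu_{n+1}\le Cn^{-2}$, \eqref{phi} gives
\[
\Big|\int\mu_n-\int\mu_{n+1}\Big|\le Cn^{-4}+\ell_nJ_{n+1}\le Cn^{-2}.
\]
As $\int\mu_M=1$, we conclude that
\[
\int_\tau^{T_*}\mu_m\ge1-\frac Cm-\frac{2J_m}{T_*}\ge\frac12 .
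\]
Together with the bound on $I_m$, this yields, uniformly in $M$,
\begin{equation}\label{sep}
c\,\nu_m\int_0^{T_*}y_m\,\d t\ge\tfrac14e^{-2m},\qquad c=\pm1 .
\end{equation}

\step4 We let $M\to\infty$. The jump changes the energy by at most $3e^{-2M}$, and it does not occur in any fixed coordinate once $M$ is large. By \eqref{energy}, each fixed coordinate is Lipschitz continuous, uniformly in large $M$. As in the classical Galerkin construction, a subsequence of $X^{M,c}$ converges in $L^2_{\rm loc}(\R_+;\HH)$, and locally uniformly in each coordinate, to a global Leray--Hopf solution $X^c$.

By \eqref{sep}, the solutions $X^{1}$ and $X^{-1}$ are different on $[0,T_*]$. The bounds \eqref{outer} and $|a_n|,|b_n|\le2E_n$ pass to the limit, so both solutions belong to $C([0,T_*];\HH)$.

Finally, suppose that some Leray--Hopf solution $\tilde X$ is bounded in $\HH^s$ on $[0,T_*]$. We may assume $0<s<1$. By \eqref{tri}, $\partial_t\tilde X\in L^2(0,T_*;\HH^{-1})$, and $|\scal{B(X,X)}{\tilde X}|\le C\|X\|_1^2\|\tilde X\|_s$. So $\tilde X$ is an admissible test function, and \eqref{WS} holds for every Leray--Hopf solution $X$. By \eqref{tri} and interpolation,
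\[
|\scal{B(D,\tilde X)}{D}|\le C\|D\|_{1-s/4}^2\le\|D\|_1^2+C\|D\|^2 .
\]
Gronwall's lemma gives $X^{1}=\tilde X=X^{-1}$ on $[0,T_*]$, a contradiction.
\end{proof}

\subsection{Navier--Stokes equations with a reservoir}
System \eqref{NS} has the form \eqref{cell}, with
\[
H_0=\HH,\qquad B_0(u,v)=-\Pi(u\cdot\nabla)v,\qquad\Lambda_k=\lambda_k^2,\qquad\theta_k=(\kappa\lambda_k)^{-1}.
\]
The norm $\|\cdot\|_\theta$ is equivalent to the scale-critical pseudomeasure norm of Le Jan and Sznitman \cite{LS}. If $e_k$ has wave vector $\xi$, then
\begin{equation}\label{conv}
|B_k(u,v)|\le C|\xi|\sum_\eta|\hat u(\eta)||\hat v(\xi-\eta)|,\qquad
\sum_{\eta\ne0,\xi}\frac1{|\eta|^2|\xi-\eta|^2}\le\frac C{|\xi|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:3}\,{\rm(ii)}]
By \eqref{conv}, assumption \ref{H2} holds with $\Phi_k=C\lambda_k^{1/2}$, and
\[
|B_k(u,v)|\le C\kappa^{-2}\|u\|_\theta\|v\|_\theta=C\kappa^{-1}\lambda_k\theta_k\|u\|_\theta\|v\|_\theta .
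\]
This is the first part of \ref{H3} when $\kappa$ is large. In the second part, the left-hand side is at most $C_j|\xi|^{-1}$, while $\lambda_k\theta_k$ is constant. Assumption \ref{H4} holds with $L_k=\lambda_k^{1/4}$, and \ref{H5} holds because the noise and the force are smooth. So Theorem~\ref{th:1} applies.

It remains to prove smoothness on $[0,T]$. The seminorms $\xi_k$ of Section~\ref{sec:res} decay almost surely faster than any power of $\lambda_k$. By \eqref{Z} and \eqref{zbound}, so do the $(z_k^\pm)^*$. Put $V(\xi):=\sup_{[0,T]}|\hat u(\xi)|$, and recall that $V(\xi)=o(|\xi|^{-2})$. For every $a>0$, \eqref{ubound} and \eqref{conv} give
\[
V(\xi)\le C_a|\xi|^{-a-2}+C|\xi|^{-1}(V*V)(\xi).
\]
Let $\rho(\xi):=\min\{|\xi|^a,N\}$ and $S:=\sup_\xi\rho(\xi)|\xi|^2V(\xi)<\infty$. Since $\rho(\xi)\le2^a(\rho(\eta)+\rho(\xi-\eta))$,
\[
\rho(\xi)|\xi|^2V(\xi)\le C_a+C2^aS\,|\xi|\sum_{\eta\ne0,\xi}\frac{V(\eta)}{|\xi-\eta|^2}.
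\]
By \eqref{conv} and the decay of $V$, the factor multiplying $S$ tends to zero as $|\xi|\to\infty$, and it does not depend on $N$. Hence $S\le C+S/2$ uniformly in $N$, and $V(\xi)=O(|\xi|^{-a-2})$ for every $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:3}\,{\rm(i)}]
Let $X$ be a Leray--Hopf solution, and fix $T>0$.

\step1 The solution is regular for a short time. Consider the norm $\sup_{k,\pm}\lambda_k^{10}(|u_k|+|z_k^\pm|)$. In this norm the nonlinearity loses at most a factor $\lambda_k^{1/2}$, and $\lambda^{1/2}\int_0^te^{-\lambda r}\,\d r\le\sqrt t$. So Picard iteration gives a solution $\tilde X$ that is bounded in this norm on some interval $[0,t_0]$. It is an admissible test function, and $|\scal{B(D,\tilde X)}{D}|\le C\|D\|^2$. By \eqref{WS}, $X=\tilde X$ on $[0,t_0]$. In particular $|u_k|\le\theta_k/2$ on $[0,t_0]$ for large $k$.

\step2 Fix a large $k$. Let $[0,t_1]$ be the largest interval in $[0,T]$ on which $\int_0^t|u_k|\le\theta_kt/2$. By Step 1 we may assume $t_1\ge t_0$. On this interval
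\begin{equation}\label{rest}
|z_k^\pm(t)|\le e^{-\Lambda_kt/2}|z_k^\pm(0)| .
\end{equation}
Integrating Duhamel's formula for $u_k$, we find
\[
\lambda_k\int_0^{t_1}|u_k|\le|u_k(0)|+\int_0^T\big(|f_k|+|B_k(u,u)|\big)+\theta_k^{-1}\sum_\pm|z_k^\pm(0)|^2 .
\]
Since $(u\cdot\nabla)u\in L^1((0,T)\times\T^3)$, the Riemann--Lebesgue lemma and dominated convergence show that the right-hand side tends to zero as $k\to\infty$. As $\lambda_k\theta_k$ is constant, $\int_0^{t_1}|u_k|<\theta_kt_0/2$ for large $k$. This forces $t_1=T$.

Thus \eqref{rest} holds on $[0,T]$ for all but finitely many $k$. The claim follows from the smoothness of $z^\pm(0)$.
\end{proof}

\appendix
\section{The deterministic cascade}\label{sec:app}
Let $\ell_n$ and $\omega_n$ be as in \eqref{par}. Constants denoted by $C$, and those implicit in $O(\cdot)$, are absolute. We consider functions $\alpha_m,\dots,\alpha_M$ and $\beta_m,\dots,\beta_{M+1}$ that solve
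\begin{equation}\label{ab}
\begin{aligned}
\dot\alpha_n&=(\omega_nD_n-\ell_n)\alpha_n+e^{-4n}\omega_n\beta_n^2+q_n,\qquad D_n:=2\beta_n-\tfrac45\beta_{n+1},\\
\dot\beta_n&=-\ell_n\beta_n+\tfrac54\omega_{n-1}\alpha_{n-1}^2-2\omega_n\alpha_n^2-e^{-4n}\omega_n\alpha_n\beta_n+p_n,
\end{aligned}
\end{equation}
with the convention $\alpha_{m-1}=\alpha_{M+1}=0$. We put $t_{m-1}=s_{m-1}=0$ and, for $m\le n\le M$,
\[
t_n:=\inf\{t\ge0:|\alpha_n(t)|=n^{-2}\},\qquad s_n:=t_n+7\,\omega_n^{-1}\log n .
\]
We think of $\alpha_n$ as a gate, which opens at time $t_n$ and has transferred energy from $\beta_n$ to $\beta_{n+1}$ by time $s_n$.

\begin{lemma}\label{lem:cascade}
There is $m_0$ such that the following holds for $M>m\ge m_0$. Consider a solution to \eqref{ab} on $\R_+$ with
\[
|p_n|\le\ell_ne^{-3n},\quad|q_n|\le\ell_ne^{-5n},\quad|\alpha_n(0)|\le e^{-5n},\quad|\beta_n(0)-\mathbf 1_{\{n=m\}}|\le e^{-3n}.
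\]
Then all $|\alpha_n|$ and $|\beta_n|$ are bounded by $2$, and for $m\le n\le M$:
\begin{enumerate}[label=\rm(\alph*)]
\item $s_{n-1}<t_n$ and $s_n-s_{n-1}\le6n/\omega_n$;
\item $|\alpha_n|\le e^{-2n}$ and $|\beta_{n+1}|\le Ce^{-3n}$ on $[0,s_{n-1}]$;
\item $|\beta_n(s_{n-1})-1|\le0.01$;
\item $-\beta_n(s_n)\in[0.59,0.61]$, and $\beta_n(t)=\beta_n(s_n)e^{-\ell_n(t-s_n)}+O(n^{-4})$ for $t\ge s_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $[0,T')$ be the largest interval on which, for all $n$,
\begin{align}
&|\alpha_n|\le2,\qquad|\beta_n|\le2,\label{A1}\\
&|\alpha_n(t)|\le e^{-2n}&&\text{if }t\le s_{n-1},\label{A2}\\
&|\beta_n(t)|\le1.1\,e^{-\ell_n(t-t_{n-1})}+e^{-2n}&&\text{if }t\ge t_{n-1}.\label{A3}
\end{align}
We will prove strict versions of these inequalities up to and including $T'$. Since the system is finite, this gives $T'=\infty$. Until then, every time interval is intersected with $[0,T']$, and statements about later times are void.

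If $t\le s_{n-1}$, then \eqref{A2} gives $t<t_n$. By induction, $|\alpha_j(t)|\le e^{-2j}$ for all $j\ge n$; we say that these gates are \emph{closed}. A closed gate contributes $O(\ell_ne^{-3n})$ to the equation for an adjacent $\beta_n$. By \eqref{A1}, so do the last two terms of that equation, at all times. Duhamel's formula gives
\begin{equation}\label{dormant}
|\beta_{n+1}|\le Ce^{-3n}\quad\text{on }[0,s_{n-1}].
\end{equation}

We prove by induction on $n$ that, with $h:=\beta_n(s_{n-1})$,
\begin{equation}\label{ind1}
|h-1|\le\sum_{j=m-1}^{n-1}j^{-2}\le0.01,\qquad\alpha_n(s_{n-1})\ge-e^{-9n/2},
\end{equation}
and that, for $j=n-1$,
\begin{equation}\label{ind2}
|\alpha_j(t)|\le j^{-2}e^{-\omega_j(t-s_j)/20}+11e^{-3j},\qquad t\ge s_j .
\end{equation}
These hold for $n=m$. Since $\ell_{j+1}\le\omega_j/20$, estimate \eqref{ind2} implies, for $s_j\le r\le t$ and $i\in\{j,j+1\}$,
\begin{equation}\label{tail}
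\int_r^te^{-\ell_i(t-r')}\omega_j\alpha_j^2(r')\,\d r'\le Cj^{-4}e^{-\ell_i(t-r)}+Ce^{-5j}.
\end{equation}
Assume now \eqref{ind1} for $n$, and \eqref{ind2} for $j=n-1$.

\step1 The gate opens. Consider the times after $s_{n-1}$ that precede both $t_n$ and $s_{n-1}+5n/\omega_n$. On this interval $\omega_n\int\alpha_n^2\le5n^{-3}$. Gate $n+1$ is closed, gate $n-1$ contributes $O(n^{-4})$ by \eqref{tail}, and the viscous terms contribute $O(n^{3/2}e^{-n})$. Hence
\begin{equation}\label{incub}
\beta_n=h+O(n^{-3}),\qquad\beta_{n+1}=O(n^{-3}).
\end{equation}
In the time $r=\omega_n(t-s_{n-1})$, the first equation becomes $\alpha_n'=\mathsf a\alpha_n+\mathsf g$, with $1\le\mathsf a\le3$ and $\mathsf g\ge\frac12e^{-4n}$. By \eqref{ind1} and variation of constants,
\[
\alpha_n\ge-e^{3-9n/2}\quad\text{for }r\le1,\qquad\alpha_n\ge\tfrac1{10}e^{r-4n}\quad\text{for }r\ge1 .
\]
Therefore $t_n$ is reached before $r=5n$, and $\alpha_n(t_n)=n^{-2}$. This gives (a), and \eqref{incub} holds on all of $[s_{n-1},t_n]$.

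\step2 The transfer takes place. Use the time $r=\omega_n(t-t_n)\in[0,7\log n]$. Write $\alpha=\alpha_n$, $D=D_n$ and $P:=\beta_n+\frac85\beta_{n+1}$. As in Step 1,
\[
P'=\varrho_1,\qquad D'=-5\alpha^2+\varrho_2,\qquad\alpha'=D\alpha+O(e^{-n}),
\]
where $\int(|\varrho_1|+|\varrho_2|)\,\d r=O(n^{-4})$. With \eqref{incub}, this gives
\begin{equation}\label{inv}
P=h+O(n^{-3}),\qquad5\alpha^2+D^2=4h^2+O(n^{-3}).
\end{equation}
In particular $|\alpha|\le1$. Moreover $D=\bar D+O(n^{-4})$, where $\bar D(r):=D(0)-5\int_0^r\alpha^2$ is decreasing and $D(0)=2h+O(n^{-3})$. There are three phases.
\begin{itemize}
\item While $\bar D\ge\frac32$, we have $D\ge1$ and hence $\alpha\ge\frac12n^{-2}e^r$. This phase lasts at most $3\log n$.
\item While $|\bar D|\le\frac32$, \eqref{inv} gives $\bar D'=-5\alpha^2\le-\frac32$. This phase lasts at most $2$.
\item During the remaining time, which is at least $3\log n$, we have $D\le-1$. Hence $|\alpha|'\le-|\alpha|+Ce^{-n}$.
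\end{itemize}
It follows that $|\alpha_n(s_n)|\le n^{-2}$, and then $D_n(s_n)=-2h+O(n^{-3})$ by \eqref{inv}. Since $\beta_n=(P+2D)/5$ and $\beta_{n+1}=(2P-D)/4$, we obtain
\begin{equation}\label{swap}
\beta_n(s_n)=-\tfrac35h+O(n^{-3}),\qquad\beta_{n+1}(s_n)=h+O(n^{-3}).
\end{equation}
The same formulas give $|\beta_n|,|\beta_{n+1}|\le1.02$ on $[t_n,s_n]$. For large $m$, \eqref{swap} proves the first part of \eqref{ind1} for $n+1$.

\step3 The next gate has remained closed. Let $n<M$. By \eqref{dormant} for $n$ and $n+1$, and by \eqref{incub}, we have on $[0,s_n]$
\[
D_{n+1}\le Ce^{-3n}+Cn^{-3}\mathbf 1_{[s_{n-1},t_n]}+4\cdot\mathbf 1_{[t_n,s_n]} .
\]
Since $\omega_{n+1}\le C\sqrt n\,\omega_n$, it follows that for $0\le r\le t\le s_n$
\[
\int_r^t(\omega_{n+1}D_{n+1}-\ell_{n+1})\le-\tfrac12\ell_{n+1}(t-r)+C\sqrt n\log n .
\]
The term $e^{-4(n+1)}\omega_{n+1}\beta_{n+1}^2$ lies between $0$ and $4\ell_{n+1}e^{-3n}$. Variation of constants now gives
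\[
-Ce^{-5n+C\sqrt n\log n}\le\alpha_{n+1}\le Ce^{-3n+C\sqrt n\log n}\quad\text{on }[0,s_n].
\]
This proves the strict version of \eqref{A2}, and the second part of \eqref{ind1}, for $n+1$.

\step4 The gate does not reopen. For $t\ge s_n$, Duhamel's formula and \eqref{tail} with $j=n-1$ give
\begin{equation}\label{after}
\beta_n(t)=\big(\beta_n(s_n)+O(n^{-4})\big)e^{-\ell_n(t-s_n)}-2\int_{s_n}^te^{-\ell_n(t-r)}\omega_n\alpha_n^2\,\d r+O(e^{-3n}).
\end{equation}
Drop the integral, and use \eqref{swap} together with \eqref{A3} for $n+1$. We obtain
\[
D_n(t)\le(-1.18+0.88)\,e^{-\ell_n(t-s_n)}+Ce^{-2n},
\]
and therefore
\[
\omega_nD_n-\ell_n\le-\tfrac14\omega_ne^{-\ell_n(t-s_n)}-\tfrac12\ell_n .
\]
The forcing in the equation for $\alpha_n$ is at most $5\ell_ne^{-3n}$, so it contributes at most $10e^{-3n}$. The contribution of $\alpha_n(s_n)$ decays at rate at least $\omega_n/20$ until the time $s_n+1/\ell_n$. Afterwards it is at most $\exp(-e^n/20)\le e^{-3n}$. This proves \eqref{ind2} for $j=n$ and completes the induction.

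Inserting \eqref{tail} with $j=n$ into \eqref{after}, we find
\begin{equation}\label{final}
\beta_n(t)=\big(\beta_n(s_n)+O(n^{-4})\big)e^{-\ell_n(t-s_n)}+O(e^{-3n}),\qquad t\ge s_n .
\end{equation}
In the same way, $\beta_{M+1}$ satisfies \eqref{final} with $s_M$ in place of $s_{M+1}$.

\step5 We close the argument. On $[t_{n-1},s_n]$ we have $|\beta_n|\le1.02$, by Steps 1 and 2, and $\ell_n(s_n-t_{n-1})\le Cne^{-n}$. Together with \eqref{swap} and \eqref{final}, this gives the strict version of \eqref{A3}. The same reasoning applies to $\beta_{M+1}$, with $s_M$ in place of $s_{M+1}$. The strict version of \eqref{A1} follows from this and from \eqref{A2}, \eqref{dormant}, \eqref{incub}, \eqref{inv} and \eqref{ind2}. That of \eqref{A2} was proved in Step 3, and it is trivial for $n=m$.

Hence $T'=\infty$. Claim (a) was proved in Step 1, claim (b) is \eqref{A2} and \eqref{dormant}, claim (c) is \eqref{ind1}, and claim (d) follows from \eqref{swap} and \eqref{final}.
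\end{proof}

\end{document}
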